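\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cotensor}{\mathbin{\square}}

\begin{document}

\title{Highly connected manifolds of odd Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R20; Secondary 55N22, 55T15, 57R75}
\keywords{Euler characteristic, Hurewicz homomorphism, spherical class,
Stiefel--Whitney number, Thom spectrum}

\begin{abstract}
The octonionic projective plane is a $7$--connected closed smooth manifold
of odd Euler characteristic. We prove that $k$--connected closed smooth
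manifolds of odd Euler characteristic exist for every $k$. This answers
Hoekzema's question on the existence of a $4$--orientable manifold of odd
Euler characteristic. More generally, for each $k$ there is a power of two
$q$ such that the $q$th power of any closed manifold of positive dimension
is unoriented bordant to a $k$--connected manifold.

The Stiefel--Whitney numbers in question are determined by the Hurewicz
homomorphism of the Thom spectrum $T$ of a bundle over a highly connected
space. We show that every class in $H_*MU$ which is annihilated by the
reduced Steenrod algebra has a Pontrjagin power which comes from a
spherical class in $H_*T$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed smooth manifold. The parity of its Euler
characteristic is the Stiefel--Whitney number $w_n[M]$, and conditions on
the low dimensional topology of $M$ tend to make this number vanish. For
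example, it vanishes for orientable manifolds unless $4$ divides $n$, and
for spin manifolds unless $8$ divides $n$. One may ask whether a
sufficiently strong condition of this kind makes it vanish in all positive
dimensions.

The basic examples with odd Euler characteristic are the real, complex,
quaternionic and octonionic projective planes. These are $0$--, $1$--,
$3$-- and $7$--connected respectively, and the solution of the Hopf
invariant one problem shows that the list of projective planes stops there.

Hoekzema \cite{hoe20} calls $M$ \emph{$j$--orientable} if $w_i(M)=0$ for
$0<i<2^j$. She proves that a $j$--orientable manifold has even Euler
characteristic unless its dimension is divisible by $2^{j+1}$. Products of
projective planes provide $j$--orientable manifolds of odd Euler
characteristic for $j\leq 3$, and she asks whether there is any
$4$--orientable one. In \cite{hoe20b} she examines the Rosenfeld planes as
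candidates, and the question is left open. Every $8$--connected manifold is
$4$--orientable, so the existence of an $8$--connected example was also
open. We settle these questions as follows.

\begin{theorem}\label{1.1}
For each $k\geq 1$ there is a power of $2$ such that, in every positive
dimension divisible by it, there exists a $k$--connected closed smooth
manifold of odd Euler characteristic. In particular, $j$--orientable closed
manifolds of odd Euler characteristic exist for every $j$.
\end{theorem}

This is a special case of a result about all the Stiefel--Whitney numbers.

\begin{theorem}\label{1.2}
For each $k\geq 1$ there is a power of two $q$ with the following property.
If $M$ is any closed smooth manifold of positive dimension, then the
product of $q$ copies of $M$ is unoriented bordant to a $k$--connected
closed stably complex manifold.
\end{theorem}

We deduce that for every $k$ there is a $k$--connected closed smooth
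manifold of signature $1$. We also deduce that $k$--connectivity lowers the
Whitney embedding dimension $2n$ by at most a constant, for infinitely many
$n$.

The approach resembles that of Asadi-Golmankhaneh and Eccles
\cite{asa00}, who determined when the double point surface of an immersion
$M^{k+2}\looparrowright\R^{2k+2}$ can have odd Euler characteristic. They
read this parity from a Hurewicz image lying in a Pontrjagin ring, and then
decide which classes in the ring are spherical. A spherical class must be
annihilated by the reduced Steenrod algebra. The delicate point in their
work is that this is not enough: a class involving a Pontrjagin square
passes their homological tests and yet is not spherical. We make the same
translation, for a different Pontrjagin ring. In our ring it turns out that
all further obstructions disappear on taking a sufficiently high power. The
proof of this combines a splitting technique of Hovey and Ravenel
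\cite{hov95} with a determinant construction. It does not produce explicit
manifolds.

Section~2 reduces Theorems~\ref{1.1} and \ref{1.2} to a statement about
spherical classes. That statement is proved in three steps, which occupy
Sections~3, 4 and 5. Section~6 contains the applications to signatures and
embeddings. In Section~7 we compare the results with earlier work and say
what remains unknown.

\section{The Stiefel--Whitney numbers of highly connected manifolds}

We write $H_*$ and $H^*$ for homology and cohomology with coefficients in
$\F_2$, and $h$ for the mod~$2$ Hurewicz homomorphism. All classes are
homogeneous. It is enough to prove the theorems for $k\geq 2$, and we fix
such a $k$.

Let $ku$ be the connective complex $K$--theory spectrum and let
$\beta\in\pi_2ku$ be the Bott element. Choose the ring map
$MU\rightarrow ku$ which sends the first Chern class of a line bundle $L$
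to $\beta^{-1}(L-1)$. Applying $\Omega^\infty$ to the composite
\[
\Sigma^{2k}MU\longrightarrow\Sigma^{2k}ku
\stackrel{\beta^{k-1}}{\longrightarrow}\Sigma^2ku
\]
gives an infinite loop map
\[
\gamma\colon Y=\Omega^\infty\Sigma^{2k}MU\longrightarrow BU .
\]
The space $Y$ is $(2k-1)$--connected and of finite type. Let $T$ be the
Thom spectrum of $\gamma$. It is a commutative ring spectrum, and $\gamma$
induces a ring map
\[
\theta\colon T\longrightarrow MU
\]
(see \cite{lew86}, Chapter~IX). The Thom isomorphisms identify
$\theta_*\colon H_*T\rightarrow H_*MU$ with the homomorphism of Pontrjagin
rings $\gamma_*\colon H_*Y\rightarrow H_*BU$.

The reason for using $Y$ rather than a connective cover of $BU$ is Wilson's
theorem that $H_*(Y;\Z)$ is torsion free and concentrated in even
dimensions (\cite{wil73}, \cite{rav77}). It follows that $T$ has a cell
structure of finite type with all its cells in even dimensions.

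\begin{proposition}\label{2.1}
Let $X$ be a closed stably complex manifold of dimension $n\geq 4k$, with
bordism class $[X]\in\pi_nMU$. Suppose that
\[
\theta_*h(\alpha)=h[X]\in H_nMU
\]
for some $\alpha\in\pi_nT$. Then $X$ is unoriented bordant to a
$(2k-1)$--connected closed stably complex manifold.
\end{proposition}

\begin{proof}
By the Pontrjagin--Thom construction, $\alpha$ is represented by a closed
manifold $N^n$ with a lift $N\rightarrow Y$ of its stable normal bundle.
Surgery below the middle dimension allows us to assume that this lift is a
$2k$--connected map (see \cite{kre99}). Then $N$ is $(2k-1)$--connected.

The normal Stiefel--Whitney numbers of $N$ are the Kronecker products of
the image of $\theta_*h(\alpha)$ in $H_nMO$ with classes in $H^nMO$. They
therefore agree with those of $X$, and so $N$ and $X$ are unoriented
bordant by Thom's theorem.
\end{proof}

Call a homology class \emph{annihilated} if it is killed by the dual
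Steenrod operations $\Sq^i_*$ for all $i>0$. Equivalently, it is a primitive
for the coaction of the dual Steenrod algebra. Spherical classes are
annihilated. The main technical result is the following partial converse.

\begin{theorem}\label{2.2}
There is a power of two $q_0$, depending only on $k$, such that for every
annihilated class $z\in H_*MU$ there exists $\alpha\in\pi_*T$ with
\[
\theta_*h(\alpha)=z^{q_0}.
\]
\end{theorem}

We first show that this gives the results in the introduction.

\begin{proof}[Proof of Theorem~\ref{1.2}]
Replacing each $\alpha$ by a power, we may suppose that $q_0\geq 2k$. By a
theorem of Milnor \cite{mil65}, $M\times M$ is unoriented bordant to a
stably complex manifold $X$. The class $z=h[X]$ is annihilated, and
$z^{q_0}=h[X^{q_0}]$. The manifold $X^{q_0}$ has dimension
$2q_0\dim M\geq 4k$. So Theorem~\ref{2.2} and Proposition~\ref{2.1} give
the result, with $q=2q_0$.
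\end{proof}

\begin{proof}[Proof of Theorem~\ref{1.1}]
Apply Theorem~\ref{1.2} to $\R P^{2i}$, which has Euler characteristic $1$.
The parity of the Euler characteristic is an unoriented bordism invariant.
We obtain a $k$--connected manifold of odd Euler characteristic in dimension
$2qi$ for every $i\geq1$. It is $j$--orientable if $k\geq 2^j-1$.
\end{proof}

Every element of $\pi_*T_{(2)}$ has an odd multiple which comes from
$\pi_*T$, and the two have the same image under $h$. Hence in the proof of
Theorem~\ref{2.2}, that is throughout Sections~3--5, we may and do localize
all spectra at $2$.

\section{Step 1: the homology of $T$}

Let $S\subseteq H_*MU$ be the image of $\theta_*$. Recall that
$H_*MU\cong H_*BU=\F_2[b_1,b_2,\ldots]$, where $b_n$ comes from the
generator of $H_{2n}\C P^\infty$.

\begin{lemma}\label{3.1}
{\rm(a)} The subring $S$ contains the $2^{k-1}$th power of every element of
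$H_*MU$.

{\rm(b)} For each $i\geq k$, it contains an element congruent to
$b_{2^i-1}$ modulo decomposables.
\end{lemma}

\begin{proof}
We work with $\gamma_*$. The effect in homology of a map
$(\C P^\infty)^k\rightarrow BU$ is recorded by a power series in
$H_*BU[[x_1,\ldots,x_k]]$, where the $x_i$ are the generators of
$H^*(\C P^\infty)^k$. A sum of virtual bundles corresponds to the product of
the series. For a line bundle $L$, the virtual bundle $L-1$ corresponds to
$b(c_1L)$, where $b(x)=1+\sum_{n\geq1} b_nx^n$.

Let $L_1,\ldots,L_k$ be the canonical line bundles. The product of their
first Chern classes in $MU^{2k}(\C P^\infty)^k$ is a map to $Y$, and its
composite with $\gamma$ classifies $\prod_i(L_i-1)$. Therefore all the
coefficients of the series
\[
f(x_1,\ldots,x_k)=\prod_{J\subseteq\{1,\ldots,k\}}
b\Bigl(\sum_{i\in J}x_i\Bigr)^{(-1)^{k-|J|}}
\]
lie in $S$.

Put $x_1=\dots=x_k=x$. The subsets of even size contribute $1$, and each of
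the $2^{k-1}$ subsets of odd size contributes $b(x)^{(-1)^{k-1}}$. Hence the
coefficients of
\[
b(x)^{2^{k-1}}=1+\sum_{n\geq 1} b_n^{2^{k-1}}x^{2^{k-1}n}
\]
lie in $S$. This proves (a).

Now suppose that $n_1,\ldots,n_k$ are positive and have sum $n$. Modulo
decomposables, the coefficient of $x_1^{n_1}\cdots x_k^{n_k}$ in $f$ is
$b_n$ times the multinomial coefficient $n!/(n_1!\cdots n_k!)$, since only
$J=\{1,\ldots,k\}$ contributes. For $n=2^i-1$ with $i\geq k$, this
multinomial coefficient is odd for the sequence
$(1,2,\ldots,2^{k-2},2^i-2^{k-1})$. This proves (b).
\end{proof}

Let $P_*=\F_2[t_1,t_2,\ldots]$, where $t_i=\xi_i^2$ has dimension
$2(2^i-1)$, be the Hopf subalgebra of squares in the dual Steenrod algebra.
Its dual $P$ is the quotient of the Steenrod algebra by the two-sided ideal
generated by $\Sq^1$, and $H^*BP\cong P$ \cite{bro66}. The homology of a
spectrum with only even dimensional cells is a $P_*$--comodule.

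The Thom class $MU\rightarrow H\F_2$ induces a surjection of comodule
algebras $H_*MU\rightarrow P_*$. Let $B\subseteq P_*$ be the image of $S$,
let $B^+$ be its augmentation ideal, and put
\[
\Phi=P_*/B^+P_* .
\]
Since $B$ is a subcomodule, the coproduct of an element $b\in B^+$ lies in
$b\otimes1+P_*\otimes B^+$. Hence $\Phi$ is a quotient Hopf algebra of
$P_*$, and $B$ is contained in the cotensor product
$P_*\cotensor_\Phi\F_2$.

\begin{corollary}\label{3.2}
{\rm(a)} The algebra $\Phi$ is generated by $t_1,\ldots,t_{k-1}$, and every
element of its augmentation ideal has zero $2^{k-1}$th power. In particular
$\Phi$ is finite dimensional.

{\rm(b)} $B=P_*\cotensor_\Phi\F_2$.
\end{corollary}

\begin{proof}
The surjection $H_*MU\rightarrow P_*$ is onto on indecomposables, and so it
sends $b_{2^i-1}$ to $t_i$ modulo decomposables. Thus (a) follows from
Lemma~\ref{3.1}.

Put $B'=P_*\cotensor_\Phi\F_2$. By the Milnor--Moore theorem \cite{mil65b},
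$P_*\cong B'\otimes\Phi$ as graded vector spaces. On the other hand, lifts
of a basis of $\Phi$ generate $P_*$ as a $B$--module. So in each dimension
$B\otimes\Phi$ is at least as large as $B'\otimes\Phi$. As $B\subseteq B'$,
it follows that $B=B'$.
\end{proof}

\section{Step 2: smashing with a finite spectrum}

For a finite spectrum $F$ we write $F^\vee$ for the Spanier--Whitehead
dual, and we identify $H_*(F\wedge F^\vee)$ with $\End(H_*F)$.

\begin{theorem}\label{4.1}
There is a finite spectrum $F$ with $D$ cells, all of even dimension, where
$D$ is a power of $2$, such that $E=T\wedge F\wedge F^\vee$ has the
following properties.

{\rm(a)} The spectrum $E$ is a wedge of even suspensions of $BP$.

{\rm(b)} For each annihilated class $y\in S$ there is an element
$\varphi\in\pi_*E$ such that
\[
(\theta_*\otimes1)h(\varphi)=y\otimes\mathrm{id}
\in H_*MU\otimes\End(H_*F).
\]
\end{theorem}

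Two lemmas are needed. The comodules in this section are bounded below and
of finite type. Such a comodule over a connected Hopf algebra is called
\emph{cofree} if its dual is a free module. Projective modules of this kind
are free, so a retract of a cofree comodule is cofree.

The first lemma is a version of the constructions of Mitchell \cite{mit85}
and J~Smith (see \cite{rav92}, Appendix~C). We give a proof using the
following standard facts. Let $V$ be a vector space of dimension $m\geq 2$
over the algebraic closure $\overline{\F}_2$, and let $r\geq1$.

\begin{enumerate}
\item[(R1)] The Steinberg module $\mathrm{St}_r$ of $SL(V)$ has dimension
$2^{rm(m-1)/2}$ and is injective over the $r$th Frobenius kernel of
$SL(V)$. It is the restriction of the indecomposable tilting module of
$GL(V)$ with highest weight $(2^r-1)(m-1,\ldots,1,0)$. (See \cite{jan03},
II.3.18, II.10.2 and Chapter~II.E.)

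\item[(R2)] The restriction of an injective module for a finite group
scheme to a closed subgroup scheme is injective. (See \cite{jan03}, I.4.12
and I.5.13.)

\item[(R3)] If $\lambda$ is a partition of $n$ into at most $m$ distinct
positive parts, then the indecomposable tilting module with highest weight
$\lambda$ is a direct summand of $V^{\otimes n}$. (See \cite{erd94} or
\cite{mat00}.)

\item[(R4)] The homomorphism
$\overline{\F}_2[\Sigma_n]\rightarrow\End_{GL(V)}(V^{\otimes n})$ is onto
\cite{dec76}.
\end{enumerate}

\begin{lemma}\label{4.2}
There is a finite spectrum $F$ with $D$ cells, all of even dimension, where
$D$ is a power of $2$, such that $H_*F$ is a cofree $\Phi$--comodule.
\end{lemma}

\begin{proof}
Let $m=2^{k-1}$, $r=k-1$ and $V=\tilde H_*\C P^m\otimes\overline{\F}_2$.
The coaction defines a unitriangular representation on $V$ of the finite
group scheme $G=\operatorname{Spec}(\Phi\otimes\overline{\F}_2)$. For
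$1\leq i\leq k-1$, the matrix coefficient joining the classes in dimensions
$2$ and $2^{i+1}$ is $t_i$, up to conjugation. By Corollary~\ref{3.2}(a)
these coefficients generate $\Phi$, so that $G$ is a closed subgroup scheme
of $SL(V)$. By the same corollary it lies in the $r$th Frobenius kernel.
Hence $\mathrm{St}_r$ is an injective $G$--module, by (R1) and (R2).

By (R1), (R3) and (R4), we have $\mathrm{St}_r\cong eV^{\otimes n}$ for some
$n$ and some idempotent $e\in\overline{\F}_2[\Sigma_n]$. Since $\F_2$ is a
splitting field for $\Sigma_n$, after conjugation we may take
$e\in\F_2[\Sigma_n]$.

We claim that $e$ lifts to an idempotent of $\Z_{(2)}[\Sigma_n]$. It lifts
to an idempotent $\hat e$ over the $2$--adic integers $\Z_2$. As
$\Q[\Sigma_n]$ is a product of matrix algebras over $\Q$, we can write
$\hat e=ge_0g^{-1}$, with $e_0$ an idempotent of $\Q[\Sigma_n]$ and $g$ a
unit of $\Q_2[\Sigma_n]$. Replacing $g$ by a sufficiently close unit of
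$\Q[\Sigma_n]$ gives a rational idempotent congruent to $\hat e$ modulo
$2\Z_2[\Sigma_n]$. This is the required lift.

Let $F$ be the summand of the suspension spectrum of $(\C P^m)^{\wedge n}$
which is split off by this idempotent. Its $\Z_{(2)}$--homology is free and
even dimensional, of rank $D=\dim\mathrm{St}_r$, and so it has a cell
structure of the stated kind. Finally,
$H_*F\otimes\overline{\F}_2\cong\mathrm{St}_r$ is injective over $G$. Thus
the dual of $H_*F$ is a projective, and hence free, module over the
connected algebra dual to $\Phi$.
\end{proof}

In the next lemma, a \emph{comodule module} over a comodule algebra is a
$P_*$--comodule with a module structure whose action map is a map of
comodules.

\begin{lemma}\label{4.3}
Let $U$ be a finite dimensional $P_*$--comodule which is cofree over $\Phi$,
and let $K$ be a comodule module over $H_*T$. Then $K\otimes U$ is a cofree
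$P_*$--comodule.
\end{lemma}

\begin{proof}
Suppose first that the action on $K$ factors through $B$. The shearing map
$a\otimes u\mapsto\sum au'\otimes u''$, where $\sum u'\otimes u''$ is the
coaction on $u$, gives an isomorphism
\[
B\otimes U=(P_*\cotensor_\Phi\F_2)\otimes U\cong P_*\cotensor_\Phi U
\]
of comodule modules over $B$. Here we have used Corollary~\ref{3.2}(b).

Since $U$ is cofree over $\Phi$, it is a retract of the extended comodule
$\Phi\otimes U$. Applying $P_*\cotensor_\Phi(-)$, we find that $B\otimes U$
is a retract of the extended comodule $P_*\otimes U$, as a comodule module
over $B$. Therefore
\[
K\otimes U=K\otimes_B(B\otimes U)
\]
is a retract of $K\otimes_B(P_*\otimes U)$. The latter is a comodule module
over $P_*$ itself, and so is cofree by the fundamental theorem on Hopf
modules. Hence $K\otimes U$ is cofree.

In general, let $J$ be the kernel of $H_*T\rightarrow B$. It is an ideal and
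a subcomodule, and it lies in positive dimensions. So the filtration of $K$
by the subcomodules $J^iK$ is finite in each dimension. Each quotient
$J^iK/J^{i+1}K$ is a comodule module over $B$. By the first case, the dual
of $K\otimes U$ is the union of an increasing sequence of submodules with
free successive quotients. It is therefore free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{4.1}]
Take $F$ from Lemma~\ref{4.2} and put $U=\End(H_*F)$. This is the tensor
product of $H_*F$ with its dual, and so is cofree over $\Phi$.

By Lemma~\ref{4.3} with $K=H_*T$, the cohomology $H^*E$ is a free
$P$--module. Since $E$ has only even dimensional cells, each element of a
basis lifts to $BP^*E$. These lifts define a map from $E$ to a product of
finite type, or equivalently a wedge, of even suspensions of $BP$. The map
is an isomorphism in mod~$2$ cohomology and hence an equivalence. This
proves (a).

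For (b), let $K$ be the kernel of $\theta_*$. In the exact sequence of
comodules
\[
0\longrightarrow K\otimes U\longrightarrow H_*E
\longrightarrow S\otimes U\longrightarrow 0
\]
the first term is cofree by Lemma~\ref{4.3}, and so the sequence splits.
Hence the annihilated class $y\otimes\mathrm{id}$ lifts to an annihilated
class in $H_*E$. In a wedge of suspensions of $BP$, the annihilated classes
are spanned by the bottom classes of the summands, and so they are all
spherical. This gives $\varphi$.
\end{proof}

\section{Step 3: determinants and their powers}

It remains to pass from $\pi_*E$ to $\pi_*T$. The trace is of no use for
this, since $y\otimes\mathrm{id}$ has trace $Dy=0$. We use the determinant
instead. It is not defined on homotopy groups, but it is defined on the zero
line of the Adams--Novikov spectral sequence.

Let $I$ be the fibre of the unit $S^0\rightarrow MU$, and put
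$T_s=I^{\wedge s}\wedge T$. The Adams--Novikov spectral sequence
$\{\mathcal E_r^{s,t}\}$ of $T$ is the spectral sequence of the tower
$T=T_0\leftarrow T_1\leftarrow\cdots$. It is multiplicative, and graded
commutative from $\mathcal E_2$ onwards (see \cite{rav86}, Chapter~2). We
have $\mathcal E_1^{0,*}=MU_*T$, and $\mathcal E_2^{0,*}$ is the equalizer
of the two unit maps
\[
\pi_*(MU\wedge T)\rightrightarrows\pi_*(MU\wedge MU\wedge T).
\]
More generally, an element of $MU_*T$ lies in $\mathcal E_r^{0,*}$ if and
only if its boundary in $\pi_*T_1$ lifts to $\pi_*T_r$. Write
$\rho\colon MU_*T\rightarrow H_*T$ for the ring homomorphism induced by the
Thom class.

\begin{proposition}\label{5.1}
For each annihilated class $y\in S$ there is an element
$c\in\mathcal E_2^{0,*}$ with $\theta_*\rho(c)=y^D$.
\end{proposition}

\begin{proof}
Take $\varphi\in\pi_dE$ as in Theorem~\ref{4.1}(b), and regard it as a map
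$\Sigma^dF\rightarrow T\wedge F$. Let $R$ be one of the ring spectra $MU$,
$MU\wedge MU$ and $H\F_2$. Then $\pi_*(R\wedge T)$ is a commutative ring
concentrated in even dimensions. Since $F$ has $D$ cells, all of even
dimension, $\pi_*(R\wedge T\wedge F)$ is a free module of rank $D$ over this
ring. The map $\varphi$ induces an endomorphism of this module of degree
$d$, which has a determinant
\[
{\det}_R\,\varphi\in\pi_{dD}(R\wedge T).
\]

A ring map $R\rightarrow R'$ between two of these spectra carries a basis
given by the cells of $F$ to another such basis. It also commutes with the
endomorphisms induced by $\varphi$. Hence it carries $\det_R\varphi$ to
$\det_{R'}\varphi$.

Put $c=\det_{MU}\varphi$. Both unit maps send $c$ to
$\det_{MU\wedge MU}\varphi$, and so $c\in\mathcal E_2^{0,*}$. Similarly
$\rho(c)=\det_{H\F_2}\varphi$, which is the determinant of the matrix
$h(\varphi)\in H_*T\otimes\End(H_*F)$. Therefore
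\[
\theta_*\rho(c)=\det(y\otimes\mathrm{id})=y^D.\qedhere
\]
\end{proof}

The differentials are controlled by the following lemma.

\begin{lemma}\label{5.2}
{\rm(a)} The group $\mathcal E_r^{s,t}$ is killed by $D$ whenever $r\geq2$
and $s>0$.

{\rm(b)} There is an integer $\ell\geq1$ such that $T_\ell\rightarrow T$ is
null homotopic.
\end{lemma}

\begin{proof}
The composite $S^0\rightarrow F\wedge F^\vee\rightarrow S^0$ of the
coevaluation and the evaluation has degree equal to the Euler characteristic
of $F$, which is $D$. So multiplication by $D$ on $T$ factors through $E$.
By Theorem~\ref{4.1}(a), $E$ is a retract of an $MU$--module, and so its
Adams--Novikov $\mathcal E_2$--term is concentrated on the zero line. This
proves (a) for $r=2$, and the later terms are subquotients.

For (b), consider the spectra $X$ for which
$I^{\wedge\ell}\wedge X\rightarrow X$ is null for some $\ell$. This class is
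closed under suspensions, retracts and cofibres. It contains every
$MU$--module, with $\ell=1$, and so it contains $E$. Thus the finite spectra
$Z$ for which $T\wedge Z$ lies in the class form a thick subcategory
containing $F\wedge F^\vee$. By the thick subcategory theorem of Hopkins and
Smith \cite{hop98}, a thick subcategory of finite $2$--local spectra which
contains a spectrum with non-zero rational homology contains them all. In
particular it contains $S^0$, which proves (b).
\end{proof}

\begin{corollary}\label{5.3}
If $c\in\mathcal E_2^{0,*}$, then $c^{D^{\ell-1}}$ lies in the image of the
Hurewicz homomorphism $\pi_*T\rightarrow MU_*T$.
\end{corollary}

\begin{proof}
Suppose that $x\in\mathcal E_r^{0,*}$, with $r\geq2$. Since $x$ has even
dimension,
\[
d_r(x^D)=Dx^{D-1}d_r(x)=0
\]
by Lemma~\ref{5.2}(a), and so $x^D\in\mathcal E_{r+1}^{0,*}$. By induction,
$c^{D^{\ell-1}}\in\mathcal E_{\ell+1}^{0,*}$. This means that its boundary
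in $\pi_*T_1$ lifts to $\pi_*T_{\ell+1}$. But $T_{\ell+1}\rightarrow T_1$
is the smash product of $I$ with the null map $T_\ell\rightarrow T$. So the
boundary is zero, and $c^{D^{\ell-1}}$ comes from $\pi_*T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{2.2}]
Let $z\in H_*MU$ be annihilated. Then $y=z^{2^{k-1}}$ is annihilated, and it
lies in $S$ by Lemma~\ref{3.1}(a). Take $c$ as in Proposition~\ref{5.1}. By
Corollary~\ref{5.3} there is an element $\alpha\in\pi_*T$ whose Hurewicz
image in $MU_*T$ is $c^{D^{\ell-1}}$. Then
\[
\theta_*h(\alpha)=\theta_*\rho(c)^{D^{\ell-1}}=y^{D^\ell}=z^{q_0},
\qquad\text{where } q_0=2^{k-1}D^\ell .
\]
The number $q_0$ is a power of $2$ and does not depend on $z$.
\end{proof}

This completes the proofs of Theorems~\ref{1.1} and \ref{1.2}.

\section{Signatures and embeddings}

Our first application shows that no connectivity hypothesis forces a
divisibility condition on the signature in all dimensions.

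\begin{theorem}\label{6.1}
For each $k\geq1$ there exists a $k$--connected closed oriented smooth
manifold of positive dimension with signature $1$.
\end{theorem}

\begin{proof}
By Theorem~\ref{1.1} there is a $k$--connected manifold $N$ of odd Euler
characteristic whose dimension $n$ is a positive multiple of $4$. Its
signature $\sigma$ is odd. Choose $m\geq2$ such that $2m>k$, such that $n$
divides $4m$, and such that $p-1$ divides $2m$ for every prime $p$ dividing
$\sigma$. The product of $4m/n$ copies of $N$ is a $k$--connected
$4m$--manifold whose signature is a power of $\sigma$.

By the work of Kervaire and Milnor \cite{ker63}, together with Adams'
calculation of the image of $J$ at odd primes \cite{ada66}, there is a
$(2m-1)$--connected closed smooth $4m$--manifold whose signature is a power
of $2$ times
\[
(2^{2m-1}-1)\cdot\operatorname{numerator}(|B_{2m}|/4m),
\]
where $B_{2m}$ is the Bernoulli number. Let $p$ be a prime dividing
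$\sigma$. Then $2(2^{2m-1}-1)\equiv-1\bmod p$. By von Staudt's theorem, $p$
divides the denominator of $B_{2m}$, and so it does not divide the numerator
above.

We thus have two $k$--connected $4m$--manifolds with coprime signatures. A
connected sum of suitably oriented copies of them has signature $1$.
\end{proof}

Haefliger \cite{hae61} proved that a $k$--connected closed $n$--manifold
embeds in $\R^{2n-k}$ if $n\geq 2k+3$. Our second application shows that
the saving over Whitney's theorem cannot tend to infinity with $n$.

\begin{theorem}\label{6.2}
Let $k$ and $q$ be as in Theorem~\ref{1.2}, and let $n=2^iq$ with $i\geq1$.
Then there is a $k$--connected closed smooth $n$--manifold which does not
embed in $\R^{2n-q}$.
\end{theorem}

\begin{proof}
The total normal Stiefel--Whitney class of $M=\R P^{2^i}$ is
$1+a+\dots+a^{2^i-1}$, where $a$ generates $H^1M$. Hence, in the product of
$q$ copies of $M$,
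\[
\overline w_{n-q}=(a_1\cdots a_q)^{2^i-1},
\]
and the monomial $a_1\cdots a_q$ occurs in $\overline w_q$. It follows that
$\overline w_q\overline w_{n-q}[M^q]=1$. The $k$--connected manifold given
by Theorem~\ref{1.2} has the same Stiefel--Whitney numbers, and so its class
$\overline w_{n-q}$ is non-zero. But the top Stiefel--Whitney class of the
normal bundle of an embedding of a closed manifold in Euclidean space is
zero (\cite{mil74}, Corollary~11.4).
\end{proof}

\section{Comparison with earlier results}

Hoekzema's theorem and Theorem~\ref{1.1} together give a qualitative
description of the possible dimensions.

\begin{proposition}\label{7.1}
For each $j\geq0$ there is a power of two $d_j\geq2^{j+1}$ with the
following property. A $j$--orientable closed manifold of odd Euler
characteristic has dimension divisible by $d_j$, and there is such a
manifold in every sufficiently large dimension divisible by $d_j$.
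\end{proposition}

\begin{proof}
The set of dimensions of such manifolds is closed under addition, as we may
take products. So it contains all sufficiently large multiples of its
greatest common divisor $d_j$. It contains a power of $2$ by
Theorem~\ref{1.1}, and $2^{j+1}$ divides $d_j$ by \cite{hoe20}.
\end{proof}

The projective planes show that $d_j=2^{j+1}$ for $j\leq3$. We do not
determine $d_j$ for $j\geq4$. In particular we do not decide whether there
is a $4$--orientable example in the lowest dimension allowed by Hoekzema's
theorem, which is $32$. The number $D$ in our proof is explicit, but the
integer $\ell$ comes from the thick subcategory theorem, and we have no
estimate for it.

The homotopy theory used here owes most to Hovey and Ravenel \cite{hov95}.
They smashed highly connected bordism spectra with finite spectra of the
Mitchell--Smith kind in order to obtain wedges of copies of $BP$, and used
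this to bound torsion and Adams--Novikov differentials. See also
\cite{hov97} for $v_n$--elements in such spectra. Theorem~\ref{4.1}(a) and
Lemma~\ref{5.2} are results of this type. We have proved them in the form we
need and do not claim them as new. Taking powers in order to pass a finite
number of differentials, as in Corollary~\ref{5.3}, is also a familiar
device (compare \cite{hop98} and \cite{mat19}).

The additional step is the combination of Theorem~\ref{4.1}(b) and
Proposition~\ref{5.1}. It adapts the norm construction from the invariant
theory of finite group schemes, and it supplies integral classes on the zero
line with prescribed Stiefel--Whitney numbers. It is this which allows a
Hurewicz criterion for odd Euler characteristic, like that used in \cite{asa00} mainly
to rule manifolds out, to be used here to prove that they exist.

\end{document}
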